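\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cP}{\mathcal{P}}

\title{Name-Independent Compact Routing Needs Twice the Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A labeled routing scheme chooses the addresses of the vertices, and a name-independent scheme must work with addresses chosen by an adversary. With $\Ot(\sqrt n)$ storage per vertex, the optimal stretch is $3$ in both models. With $\Ot(n^{1/k})$ storage, the best known lower bound in either model was $2k-1$. Chechik, Kadria, Lifshitz, and Roditty recently obtained expected stretch $2k-1$ for labeled routing and $4k-5$ for name-independent routing, with $\Ot(n^{1/k})$ average storage, and left this gap open.

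We show that the factor of two is necessary. Every name-independent scheme with $\Ot(n^{1/k})$ average storage has expected stretch at least $4k-O(\sqrt k)$, so the optimal expected stretch is $(4-o(1))k$. The bound does not use the girth conjecture or any other assumption. It allows arbitrary tables and unbounded headers, and it holds in unweighted graphs of maximum degree three, even if every vertex knows the whole graph apart from the names. It also separates labeled from name-independent routing in the classical setting of deterministic routing with worst-case storage, for all large $k$.

For schemes that search for a stored record of the destination, we prove that $4k-5$ is exactly optimal, for every $k\ge3$.
\end{abstract}

\section{Introduction}\label{S-Intro}

A routing scheme for an undirected graph with $n$ vertices places a \emph{routing table} at every vertex. A message carries the address of its destination and a header, and every vertex on its way consults its own table to choose the next edge. Let $d(u,v)$ be the distance from $u$ to $v$, and let $\hat d(u,v)$ be the length of the route. The scheme has \emph{stretch} $\alpha$ if $\hat d(u,v)\le\alpha\,d(u,v)$ for all $u,v$. A randomized scheme has \emph{expected stretch} $\alpha$ if $\EE[\hat d(u,v)]\le\alpha\,d(u,v)$ for all $u,v$. The \emph{worst-case storage} is the size of the largest table, and the \emph{average storage} is the total size divided by $n$.

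There are two models for the addresses~\cite{ABLP90}. A \emph{labeled} scheme assigns them itself, so an address can describe where its vertex is. A \emph{name-independent} scheme receives an arbitrary naming of the vertices by $1,\ldots,n$, and the source is told only the name of the destination. This is the model for networks in which the identity of a node is separate from its location. A basic question is how much this separation costs.

The known results suggested that in general graphs it might cost nothing. With $\Ot(\sqrt n)$ storage,\footnote{$\Ot(\cdot)$ suppresses factors polylogarithmic in $n$. Throughout the paper, $k$ is fixed and $n$ grows.} Thorup and Zwick~\cite{TZ01} obtained the optimal labeled stretch $3$, and Abraham, Gavoille, Malkhi, Nisan, and Thorup~\cite{AGMNT08} obtained the same stretch with arbitrary names. With $\Ot(n^{1/k})$ storage, both models admit stretch $O(k)$~\cite{TZ01,AGM06u}, and the best lower bound in both was $2k-1$. For labeled routing, this bound assumes the Erd\H{o}s girth conjecture~\cite{TZ01,Zin22}. For name-independent routing with worst-case storage, Abraham, Gavoille, and Malkhi~\cite{AGM06l} proved it unconditionally, using weighted stars.

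Recently, Chechik, Kadria, Lifshitz, and Roditty~\cite{CKLR26} reached expected stretch $2k-1$ for labeled routing with $\Ot(n^{1/k})$ average storage. For name-independent routing with the same storage they reached $4k-5$. They showed that their analysis cannot give less, and left the gap between $2k-1$ and $4k-5$ open. We prove that the leading coefficient $4$ is optimal. Table~\ref{tab} compares the bounds.

\paragraph{Our techniques.}
Our hard graphs have short cycles, and their topology is public. They come from a system of points and lines with two properties. First, a short closed walk pays twice for every direction in which it moves. We obtain this by taking as points the matrices with a fixed Gram matrix. Second, the tables along such a walk say almost nothing about the names in any other direction. We obtain this from a repair scheme for Reed--Solomon codes, carried out in a real number field. Section~\ref{S-Over} explains both ideas.

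\subsection{A lower bound for all schemes}
Our main result is the following.

\begin{theorem}\label{T-main}
For every integer $k\ge8$, every name-independent routing scheme with $\Ot(n^{1/k})$ average storage has expected stretch at least $4k-4\sqrt{2k}-2$, even on unweighted graphs of maximum degree three.
\end{theorem}

We make no assumption on what the tables contain, on the size of the headers, or on local computation. The theorem covers deterministic schemes and worst-case storage as special cases. It follows from a trade-off with two parameters.

\begin{theorem}\label{T-tradeoff}
Let $2\le s\le m$ be integers, let $0<\gamma<\frac{s-1}{sm}$, and let $\eps>0$. For infinitely many $n$, there is a connected unweighted graph with $n$ vertices and maximum degree three with the following property. For every name-independent scheme that stores at most $n^{1+\gamma}$ bits in total, there are a naming and vertices $u,v$ with $d(u,v)=n^{\Omega(1)}$ and
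\[
\EE[\hat d(u,v)]\ge(4m-2s+3-\eps)\,d(u,v).
\]
\end{theorem}

Since $d(u,v)=n^{\Omega(1)}$, allowing an additive error of $n^{o(1)}$ does not help. Combining Theorem~\ref{T-main} with the schemes of~\cite{CKLR26} determines the cost of name independence.

\begin{corollary}\label{C-sep}
With $\Ot(n^{1/k})$ average storage, the optimal expected stretch of name-independent routing is $4k-O(\sqrt k)$, whereas that of labeled routing is at most $2k-1$. For all large $k$, name-independent routing also needs larger stretch than labeled routing when the routing is deterministic, the graph is unweighted, and the storage is $\Ot(n^{1/k})$ at every vertex.
\end{corollary}

In terms of storage, a name-independent scheme with expected stretch $2k-1$ needs tables of average size $n^{(2-o_k(1))/k}$, almost the square of what a labeled scheme needs.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
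\hline
Stretch & Model & Storage & Setting & Reference\\
\hline
$\le2k-1$ & labeled & average & weighted & \cite{CKLR26}$^\star$\\
$\le3.06k+1$ & labeled & worst-case & unweighted & \cite{CKLR26}\\
$\le4k-5$ & name-independent & average & weighted & \cite{CKLR26}$^\star$\\
$\le5.78k$ & name-independent & average & weighted & \cite{CKLR26}\\
$\le11.55k$ & name-independent & worst-case & unweighted & \cite{CKLR26}\\
\hline
$\ge2k-1$ & both & average & girth conjecture & \cite{TZ01,Zin22,CKLR26}$^\star$\\
$\ge2k-1$ & name-independent & worst-case & weighted stars & \cite{AGM06l}\\
$\ge4k-4\sqrt{2k}-2$ & name-independent & average & unweighted, degree $3$ & Theorem~\ref{T-main}$^\star$\\
$\ge4k-5$ & dictionary schemes & average & unweighted, degree $3$ & Theorem~\ref{T-dict}$^\star$\\
\hline
\end{tabular}
\caption{Upper and lower bounds for storage $\Ot(n^{1/k})$. Rows marked $^\star$ bound the expected stretch.}
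\label{tab}
\end{table}

\subsection{The exact stretch of dictionary schemes}
The usual way to route on names is to store records of every vertex at several places, and to search for one of them. We call such schemes \emph{dictionary schemes} (Definition~\ref{D-dict}). The $(4k-5)$-scheme of~\cite{CKLR26} is one of them, with $\Ot(n^{1+1/k})$ records. For this class, we remove the $O(\sqrt k)$ term.

\begin{theorem}\label{T-dict}
For every integer $k\ge3$ and every $\gamma<\frac1{k-1}$, every dictionary scheme with $O(n^{1+\gamma})$ records has expected stretch at least $4k-5$, even on unweighted graphs of maximum degree three.
\end{theorem}

Thus $4k-5$ is the optimal expected stretch of dictionary schemes with $\Ot(n^{1+\gamma})$ records, in the whole range $\frac1k\le\gamma<\frac1{k-1}$.

\subsection{Related work}
Peleg and Upfal~\cite{PU89} proved the first general lower bound on the total storage of routing schemes, using graphs of high girth. Gavoille and Gengler~\cite{GG01} treated stretch below $3$. Lower bounds that exploit the names were proved for trees, by Laing and Rajaraman~\cite{LR07} and in~\cite{AGM06l}. They bound the worst-case storage. Trees cannot give a bound for average storage with a single source, since that source could store everything.

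Our proof builds on ideas from three other areas. Fixing the value of a quadratic form is the idea of Behrend~\cite{Beh46}, and for $m=2$ our systems of lines are triangle-free systems of the kind constructed by Ruzsa and Szemer\'edi~\cite{RS78}. Constructions of this type have been used for distance labeling in sparse graphs~\cite{KUV19,KKR26}. The maps of Section~\ref{S-maps} adapt the repair scheme of Tamo, Ye, and Barg~\cite{TYB17}, which uses the framework of Guruswami and Wootters~\cite{GW16}. There these maps give an efficient protocol, and here they give a lower bound. Finally, finding a small part of the memory that serves too many queries is the principle behind cell sampling~\cite{PTW10}. We choose this part algebraically, and so avoid the loss that random sampling suffers with every additional table read.

\subsection{Organization}
Section~\ref{S-Prel} defines the model, and Section~\ref{S-Over} outlines the proof. Section~\ref{S-graphs} constructs the hard graphs. Section~\ref{S-general} proves Theorems~\ref{T-main} and~\ref{T-tradeoff}, and Section~\ref{S-dict} proves Theorem~\ref{T-dict}. Section~\ref{S-Disc} lists open problems.

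\section{Preliminaries}\label{S-Prel}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices. A \emph{naming} is a bijection $\id:V\to\{1,\ldots,n\}$. Logarithms are in base $2$.

\subsection{The routing model}
We prove the lower bound in a model that is more generous than the standard one. A scheme has a random string $\omega$, independent of the naming, that contains the coins of both the preprocessing and the routing. Given $G$, $\id$, and $\omega$, it assigns a binary table to every vertex. The bound on the storage holds for every $\id$ and $\omega$.

The \emph{content} of a vertex consists of its table, its name, and the names and port numbers of its neighbors. The next edge of a route may be any function of $G$, $\omega$, the name of the destination, the sequence of vertices visited so far, and their contents. So the graph and the coins are known everywhere for free, and the message remembers everything it has seen. A route that never arrives has infinite length.

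If $G$ has maximum degree three and the tables have at most $n^{1+\gamma}$ bits in total, where $\gamma>0$, then the contents have prefix-free encodings of total length $O(n^{1+\gamma})$.

We use the following upper bounds only for comparison.

\begin{lemma}[Theorems~1, 4, and~5 of~\cite{CKLR26}]\label{L-upper}
For every integer $k\ge2$, the following schemes exist, with polylogarithmic labels and headers.
\begin{enumerate}
\item A labeled scheme with expected stretch $2k-1$ and $\Ot(n^{1/k})$ average storage.
\item A labeled scheme for unweighted graphs with deterministic routing, stretch $\frac{8k}{1+4\ln(3/2)}+1<3.06k+1$, and $\Ot(n^{1/k})$ worst-case storage.
\item A name-independent scheme with expected stretch $4k-5$ and $\Ot(n^{1/k})$ average storage.
\end{enumerate}
\end{lemma}

\subsection{Information and radicals}
We write $H$ for entropy and $I$ for mutual information. The entropy of a random variable is at most the expected length of any prefix-free encoding of it. If $X'$ has the distribution of $X$ and is independent of $Y$, then Pinsker's inequality gives, for every predicate $\phi$,
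\begin{equation}\label{e-pinsker}
\bigl|\Pr[\phi(X,Y)]-\Pr[\phi(X',Y)]\bigr|\le\sqrt{I(X;Y)}.
\end{equation}

\begin{lemma}\label{L-names}
Let $\id$ be a uniformly random naming, let $\lambda\ge2$, and let $U\subseteq V$ be a fixed set with $|U|\le n/\lambda$. For every discrete random variable $Y$,
\[
\sum_{v\in U}I(\id(v);Y)\le H(Y)+2|U|/\lambda .
\]
\end{lemma}
\begin{proof}
The restriction $\id|_U$ is uniform on at least $(n-n/\lambda)^{|U|}$ values. Hence
\[
\sum_{v\in U}H(\id(v)\mid Y)\ge H(\id|_U)-H(Y)\ge|U|\log(n-n/\lambda)-H(Y).
\]
Subtract this from $\sum_{v\in U}H(\id(v))=|U|\log n$, and use $-\log(1-x)\le2x$ for $0\le x\le\frac12$.
\end{proof}

\begin{lemma}[Besicovitch~\cite{Bes40}]\label{L-bes}
Let $p_1,\ldots,p_c$ be distinct primes, and let $s\ge2$ be an integer. The $s^c$ positive reals $p_1^{e_1/s}\cdots p_c^{e_c/s}$, for $e_1,\ldots,e_c\in\{0,\ldots,s-1\}$, are linearly independent over $\mathbb Q$.
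\end{lemma}

\subsection{Line systems}
A \emph{line system} with $c$ colors is a finite set $\cP$ of \emph{points} together with $c$ partitions of $\cP$. The parts of the $i$-th partition are the \emph{lines of color $i$}, or \emph{$i$-lines}. Lines of different colors count as different lines. We write $L_i(P)$ for the $i$-line that contains $P$. The system is \emph{connected} if its bipartite incidence graph is connected.

A \emph{tour} of length $b$ is a sequence $P_0,L_1,P_1,\ldots,L_b,P_b$ with $P_b=P_0$ and $P_{a-1},P_a\in L_a$ for every $a$. Step $a$ has the color of $L_a$. It is a \emph{move} if $P_a\ne P_{a-1}$, and a \emph{peek} otherwise.

\section{Overview}\label{S-Over}
This section is informal, and the proofs do not depend on it.

\paragraph{The framework.}
Think of the points as an $m$-dimensional grid of side $D$, and of the colors as $c\gg m$ directions in general position. The sources sit at the points. Every line holds about $D$ destinations, at distance $1$ from each of its points. The graph has about $D^m$ vertices, and we give them much less than $D$ bits each. So $k\approx m$.

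A source must find out which of its $c$ lines holds a given name, and it cannot afford to try them all. Suppose that it walks along at most $m-1$ directions. It then stays in a hyperplane. A typical hyperplane has a $1/D$ fraction of the storage. But the lines of any other direction cross it, so its points are at distance $1$ from a constant fraction of all destinations. The hyperplane cannot store where these names are. The message therefore has to use about $m$ directions.

A step to a line and on to a point costs $2$. If the message had to move in $m$ directions and then retrace its steps, the stretch would be about $4m$.

\paragraph{The difficulty.}
In a grid, there are two ways to use $m$ directions at cost about $2m$.

The first is to return by a shortcut. Any $m+1$ directions are linearly dependent, so the grid has polygons with $m+1$ sides. To exclude these by girth, we would need a dense graph whose girth nearly meets the Moore bound, and such graphs are not known to exist.

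The second is to peek at $m$ lines through the source, at cost $2$ each. These lines lie in no common hyperplane. Each of their tables is useless alone, but a scheme may encode the answer in their combination. Encodings of this kind give polynomial savings for the related problem of generalized addressing~\cite{BGKL03}. No condition on cycles can exclude peeks.

\paragraph{New techniques.}
We deal with the two difficulties separately, in one construction.
\begin{itemize}
\item \textbf{Fixing a Gram matrix.}
We make every coordinate a vector of length $r$, so a point is an $m\times r$ matrix $P$. We keep only the points with one value of $PP^\top$. For large $r$, this loses an arbitrarily small power of $D$. Every move now multiplies $P$ by a reflection. A rank argument then shows that a tour with $b$ moves spans at most $b/2$ dimensions. So shortcuts save nothing over retracing the steps.

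\item \textbf{Aligning the peeks.}
Suppose that the moves leave $s$ dimensions unused. We replace the hyperplanes by the fibers of a map $\pi$ that depends on the color $i$ of the destination. The moves preserve $\pi$, and $\pi$ separates the roughly $D$ points of every $i$-line. But on every line of every other color, $\pi$ takes only $D^{1/s}$ values. So we can add to a fiber all the lines of other colors that meet it, and its storage grows only by a factor of $D^{1/s}$ on average. Such maps exist when the directions are defined by $s$-th roots of distinct primes.
\end{itemize}
We lose $O(s)$ in the stretch for the unused dimensions, and a factor of $1-1/s$ in the exponent of the storage. Taking $s\approx\sqrt{2k}$ gives $4k-O(\sqrt k)$.

\section{The hard graphs}\label{S-graphs}
Fix integers $2\le s\le m$ and $c\ge2$, and a real $0<\delta<1$. From now on, asymptotic notation refers to $D\to\infty$. Its constants may depend on these parameters and on $\gamma$, but not on the naming or the random string.

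\begin{lemma}\label{L-system}
For arbitrarily large $D$, there is a connected line system with $c$ colors, $N\le D^m$ points, and at most $N/D^{1-\delta}$ lines, that has the following properties.
\begin{enumerate}
\item[(A)] If a tour of length at most $2m-1$ has moves of $w$ different colors, then it has at least $2w$ moves.
\item[(B)] For every color $i$ and every set $C$ of at most $m-1$ other colors, there is a map $\pi$ on the points that is injective on every $i$-line and constant on every line with color in $C$.
\item[(C)] If $|C|\le m-s$, then the map in (B) can be chosen to take at most $D^{1/s}$ values on every line whose color is not $i$.
\end{enumerate}
\end{lemma}

We prove the lemma in Sections~\ref{S-points}--\ref{S-maps}, and turn the system into a graph in Section~\ref{S-graph}.

\subsection{Points and lines}\label{S-points}
Let $p_1,\ldots,p_c$ be distinct primes, let $\alpha_i=p_i^{1/s}$, and let $R=\mathbb Z[\alpha_1,\ldots,\alpha_c]\subseteq\RR$. By Lemma~\ref{L-bes}, every element of $R$ is a unique integer combination of the $B=s^c$ monomials $\alpha_1^{e_1}\cdots\alpha_c^{e_c}$ with $0\le e_j<s$. We call these integers its \emph{coefficients}. The \emph{direction} of color $i$ is
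\[
\xi_i=(1,\alpha_i,\ldots,\alpha_i^{m-1})^\top\in\RR^m .
\]
The $\alpha_i$ are distinct, so any $m$ or fewer directions are linearly independent.

Let $r=\lceil3m^2/\delta\rceil$, let $q$ be a large integer, and let $D=q^{Br}$. There are $D^m$ matrices $P\in R^{m\times r}$ whose entries have all their coefficients in $\{0,\ldots,q-1\}$. The entries of $PP^\top$ have coefficients of size $O(q^2)$. So $PP^\top$ takes $O(q^{2Bm^2})=O(D^{2\delta/3})$ values. Let $\cP$ be the set of these matrices with the most frequent value of $PP^\top$. Then $|\cP|=\Omega(D^{m-2\delta/3})$.

Two points $P,P'\in\cP$ are on the same $i$-line if $P'-P=\xi_it^\top$ for some $t\in\RR^r$. This is an equivalence relation. Write $P^{(0)},\ldots,P^{(m-1)}\in R^r$ for the rows of $P$. Since the first entry of $\xi_i$ is $1$, we have $t=P'^{(0)}-P^{(0)}\in R^r$.

The line $L_i(P)$ is determined by the $m-1$ vectors $P^{(e)}-\alpha_i^eP^{(0)}$, for $1\le e<m$. Their entries have coefficients of size $O(q)$. Hence there are $O(q^{Br(m-1)})=O(D^{m-1})$ lines. For large $q$, the ratio of the number of points to the number of lines is therefore at least $D^{1-\delta}$. Some connected component has at least this ratio, and we keep only this component. This gives the size bounds of Lemma~\ref{L-system}.

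\subsection{Tours pay twice}\label{S-tours}
The next lemma is a variant of the classical rank inequality for matrices whose product is the identity (see Scott~\cite{Sco77}). We give a direct proof.

\begin{lemma}\label{L-reflect}
Let $P_0,P_1,\ldots,P_b=P_0$ be real $m\times r$ matrices with the same value of $P_aP_a^\top$. Suppose that $P_a-P_{a-1}=x_at_a^\top$ with nonzero $x_a\in\RR^m$ and $t_a\in\RR^r$, for $1\le a\le b$. Then $x_1,\ldots,x_b$ span a space of dimension at most $b/2$.
\end{lemma}
\begin{proof}
Let $X$ be the span of $x_1,\ldots,x_b$, and let $T$ be the span of $t_1,\ldots,t_b$. We have $\sum_ax_at_a^\top=0$. That is, the $m\times b$ matrix with columns $x_a$ times the $b\times r$ matrix with rows $t_a^\top$ is zero. Hence
\begin{equation}\label{e-rank}
\dim X+\dim T\le b .
\end{equation}

Let $z_a=P_{a-1}t_a+\frac12|t_a|^2x_a$. Expanding $P_aP_a^\top=P_{a-1}P_{a-1}^\top$ gives $z_ax_a^\top+x_az_a^\top=0$. Taking the trace gives $z_a^\top x_a=0$. Multiplying by $x_a$ on the right then gives $|x_a|^2z_a=0$, so $z_a=0$. Therefore
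\[
x_a=-\frac{2P_{a-1}t_a}{|t_a|^2}
\qquad\text{and}\qquad
P_a=P_{a-1}\Bigl(I-\frac{2t_at_a^\top}{|t_a|^2}\Bigr).
\]
The matrix in parentheses is the reflection along $t_a\in T$, so it maps $T$ onto $T$. By induction, the image $P_aT$ equals $P_0T$ for every $a$. The first equation now shows that every $x_a$ lies in $P_0T$. Hence $\dim X\le\dim T$, and \eqref{e-rank} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-system}(A)]
Delete the peeks from the tour, and let $b\le2m-1$ be the number of remaining steps. Their directions span a space of dimension $\min\{w,m\}$. By Lemma~\ref{L-reflect}, $\min\{w,m\}\le b/2<m$. Thus $b\ge2w$.
\end{proof}

\subsection{The maps}\label{S-maps}
For a polynomial $f(Z)=\sum_{e<m}f_eZ^e$ over $R$, let $\langle f,P\rangle=\sum_ef_eP^{(e)}\in R^r$. If $P'-P=\xi_jt^\top$, then
\begin{equation}\label{e-eval}
\langle f,P'\rangle-\langle f,P\rangle=f(\alpha_j)\,t .
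\end{equation}
Fix $i$ and $C$, and let $g(Z)=\prod_{j\in C}(Z-\alpha_j)$. Since $i\notin C$, we have $g(\alpha_i)\ne0$.

\begin{proof}[Proof of Lemma~\ref{L-system}(B)]
The degree of $g$ is at most $m-1$. By \eqref{e-eval}, the map $\pi(P)=\langle g,P\rangle$ has both properties.
\end{proof}

For (C), we follow the repair scheme of~\cite{TYB17}, with real radicals in place of extensions of a finite field. We need real numbers so that Lemma~\ref{L-reflect} applies to the same system.

\begin{proof}[Proof of Lemma~\ref{L-system}(C)]
Let $R_i=\mathbb Z[\alpha_j:j\ne i]$. Every $z\in R$ has a unique expression $z=\sum_{a=0}^{s-1}z_a\alpha_i^a$ with $z_a\in R_i$. Let $\tau(z)=z_0$. The map $\tau$ is $R_i$-linear, and we apply it to vectors entry by entry. Since $\deg g\le m-s$, we can define
\[
\pi(P)=\Bigl(\tau\bigl(\langle Z^eg,P\rangle\bigr)\Bigr)_{e=0}^{s-1}.
\]
If $P'-P=\xi_jt^\top$, then by \eqref{e-eval},
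\begin{equation}\label{e-diff}
\pi(P')-\pi(P)=\Bigl(\tau\bigl(\alpha_j^e\,g(\alpha_j)\,t\bigr)\Bigr)_{e=0}^{s-1}.
\end{equation}

Let $j\ne i$. Then $\alpha_j^eg(\alpha_j)\in R_i$, so the $e$-th component of \eqref{e-diff} is $\alpha_j^eg(\alpha_j)\tau(t)$. This is zero if $j\in C$. It is also zero if $\tau(P'^{(0)})=\tau(P^{(0)})$. So on a fixed $j$-line, $\pi(P)$ is determined by $\tau(P^{(0)})$. The map $\tau$ keeps $B/s$ of the $B$ coefficients of every entry. Hence $\tau(P^{(0)})$ takes at most $q^{Br/s}=D^{1/s}$ values.

Let $j=i$, and suppose that $\pi(P')=\pi(P)$. Let $z=\sum_az_a\alpha_i^a$ be an entry of $g(\alpha_i)t$. By \eqref{e-diff}, $\tau(\alpha_i^ez)=0$ for $0\le e<s$. But $\tau(z)=z_0$, and $\tau(\alpha_i^ez)=p_iz_{s-e}$ for $1\le e<s$. So $z=0$. Since $g(\alpha_i)\ne0$, we get $t=0$ and $P'=P$.
\end{proof}

\subsection{The graph}\label{S-graph}
Take the system of Lemma~\ref{L-system}, and let $\lambda=\lceil D^\delta\rceil$ and $M=\lfloor D^{1-\delta}\rfloor$. The graph $G$ has a \emph{gadget} for every point and every line, and a \emph{corridor} for every incidence.
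\begin{itemize}
\item The gadget of a point $P$ is a path with $c$ vertices. Its first vertex is the \emph{source} $u_P$.
\item The gadget of a line $L$ is a balanced binary tree with $|L|+M$ leaves. One leaf is assigned to each point of $L$. The other $M$ leaves are the \emph{targets} of $L$.
\item For every $P$ and $i$, a path with $\lambda$ edges joins the $i$-th vertex of the gadget of $P$ to the leaf of $P$ in the gadget of $L_i(P)$. This path is the corridor.
\end{itemize}
The graph is connected and has maximum degree three. It has at most $N$ targets, and the sizes of the lines sum to $cN$. Hence $\lambda N\le n=O(\lambda N)=O(D^{m+\delta})$. In particular, there are at most $n/\lambda$ targets, $\lambda=n^{\Omega(1)}$, and for $\gamma>0$,
\begin{equation}\label{e-size}
\frac{n^{1+\gamma}}{NM}=O\bigl(D^{(m+\delta)\gamma+2\delta-1}\bigr).
\end{equation}

\paragraph{Queries.}
A \emph{query} is a triple $(P,i,v)$, where $v$ is a target of $L_i(P)$. It asks for a route from $u_P$ to $v$. There are $NM$ queries of every color $i$. Every query has
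\begin{equation}\label{e-dist}
\lambda\le d(u_P,v)\le\lambda+O(\log D)=(1+o(1))\lambda .
\end{equation}

\paragraph{Traces.}
The \emph{trace} of a walk from $u_P$ lists the gadgets that it visits, without consecutive repetitions. It has the form $P_0,L_1,P_1,L_2,\ldots$, where $P_0=P$ and consecutive elements are incident. We use the terms move and peek for its steps as for tours.

The \emph{region} of a gadget consists of the gadget and the inner vertices of its corridors. Every vertex is in the region of at most one point and at most one line. At all times, a walk is in the region of the last gadget that it visited.

The route of a query $(P,i,v)$ is \emph{$h$-short} if $L_i(P)$ is among the first $h$ lines of its trace. In this case, we cut the trace at the first occurrence of $L_i(P)$ and append $P$. This gives a tour of length at most $h$ whose last step has color $i$. We call it the \emph{tour of the route}.

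\begin{lemma}\label{L-stretch}
Fix $h$. Suppose that for every $\omega$, the route of a uniformly random query under an independent uniformly random naming is $h$-short with probability at most $h/c+o(1)$. Then some naming and some query have
\[
\EE_\omega[\hat d(u_P,v)]\ge\bigl((2h+1)(1-h/c)-o(1)\bigr)\,d(u_P,v).
\]
\end{lemma}
\begin{proof}
Between consecutive gadgets of its trace, a walk crosses a whole corridor. So a route that is not $h$-short has length at least $(2h+1)\lambda$. Average over $\omega$, the naming, and the query, and use \eqref{e-dist}.
\end{proof}

\section{The lower bound for all schemes}\label{S-general}
In this section, we prove Theorems~\ref{T-main} and~\ref{T-tradeoff}. Given $m$, $s$, $\gamma$, and $\eps$ as in Theorem~\ref{T-tradeoff}, let
\[
h=2m-s+1\le2m-1 .
\]
Choose $c>h$ with $(2h+1)h/c\le\eps/2$. Since $m\gamma<1-1/s$, we can choose $\delta>0$ with
\begin{equation}\label{e-delta}
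1/s+(m+\delta)\gamma+2\delta<1 .
\end{equation}
Let $G$ be the graph of Section~\ref{S-graph}. Fix a scheme with at most $n^{1+\gamma}$ bits of tables, and fix $\omega$. The naming is uniformly random. None of the estimates below depends on the scheme or on $\omega$.

We show that a short route begins in one of a bounded number of ways (Section~\ref{S-patterns}). We then show that each of them is almost equally likely for the true name and for an unrelated name (Section~\ref{S-blind}).

\subsection{Short routes are confined}\label{S-patterns}
A \emph{pattern for color $i$} is a sequence $\Pi=(j_1,f_1,\ldots,j_b,f_b,i)$, where $0\le b<h$, every $j_a$ is a color other than $i$, and every $f_a$ is either ``move'' or ``peek''. A route \emph{follows} $\Pi$ if its trace begins with $P_0,L_1,\ldots,P_b,L_{b+1}$, step $a$ has color $j_a$ and kind $f_a$ for every $a\le b$, and $L_{b+1}$ has color $i$. There are $O(1)$ patterns. A route follows at most one pattern of each length, and so at most $h$ patterns in total.

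The pattern is \emph{confined} if its moves have at most $m-s$ different colors, or if $|\{j_1,\ldots,j_b\}|\le m-1$.

\begin{lemma}\label{L-confined}
If the route of a query $(P,i,v)$ is $h$-short, then it follows a confined pattern for color $i$.
\end{lemma}
\begin{proof}
Cut the trace at its first line of color $i$. This gives a pattern $\Pi$ for color $i$ that the route follows, and the steps of $\Pi$ are steps of the tour of the route. Let $w$ be the number of colors of the moves of this tour. If $w\le m-s$, then $\Pi$ is confined.

Otherwise, $w\ge m-s+1$. By Lemma~\ref{L-system}(A), the tour has at most $h-2w$ peeks. So it uses at most $w+(h-2w)=h-w\le m$ colors. One of them is $i$, and hence $|\{j_1,\ldots,j_b\}|\le m-1$.
\end{proof}

\subsection{Confined routes learn nothing}\label{S-blind}
For a pattern $\Pi$ for color $i$, let $\rho(\Pi)$ be the probability that the route of a uniformly random query of color $i$ follows $\Pi$. Let $\rho_0(\Pi)$ be the probability that the route from $u_P$ to the name $\sigma$ follows $\Pi$, where $P\in\cP$ and $\sigma\in\{1,\ldots,n\}$ are uniform and independent of each other and of the naming. The second experiment does not depend on $i$, so
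\begin{equation}\label{e-fake}
\sum_\Pi\rho_0(\Pi)\le h,
\end{equation}
where the sum is over the patterns for all colors.

\begin{lemma}\label{L-blind}
Every confined pattern $\Pi$ has $|\rho(\Pi)-\rho_0(\Pi)|=o(1)$.
\end{lemma}
\begin{proof}
Let $\Pi=(j_1,f_1,\ldots,j_b,f_b,i)$ and $J=\{j_1,\ldots,j_b\}$. There is a map $\pi$ on $\cP$ such that
\begin{enumerate}
\item[(i)] $\pi$ is constant on every line whose color is the color of a move of $\Pi$;
\item[(ii)] $\pi$ takes at most $D^{1/s}$ values on every line with color in $J$;
\item[(iii)] $\pi$ is injective on every $i$-line.
\end{enumerate}
Indeed, if $|J|\le m-1$, apply Lemma~\ref{L-system}(B) with $C=J$. Otherwise, apply Lemma~\ref{L-system}(C) with $C$ the set of colors of the moves.

For a value $y$ of $\pi$, let $A_y=\pi^{-1}(y)$. Let $V_y$ be the union of the regions of the points of $A_y$ and the regions of the lines with color in $J$ that meet $A_y$. Let $Y_y$ be the list of the contents of the vertices of $V_y$. The sets $A_y$ and $V_y$ are fixed, and $Y_y$ is a function of the naming.

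\emph{The event is local.}
Fix $P\in A_y$. We claim that $\sigma$ and $Y_y$ determine whether the route from $u_P$ to the name $\sigma$ follows $\Pi$. Simulate the route. Whenever its trace gains a new element, stop if this element contradicts $\Pi$ or is the $(b+1)$-st line. We can do this before reading any content in the new gadget, since the graph is known. As long as we have not stopped, every point of the trace is in $A_y$, since a peek keeps the point and a move preserves $\pi$ by~(i). Every line of the trace has its color in $J$ and contains the preceding point. So the simulation reads only contents of vertices of $V_y$, which proves the claim.

\emph{The fibers have little storage.}
The region of a point is used in one set $V_y$. By~(ii), the region of a line is used in at most $D^{1/s}$ of them. So every vertex is in at most $1+D^{1/s}$ sets $V_y$, and
\begin{equation}\label{e-entropy}
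\sum_yH(Y_y)=O\bigl(D^{1/s}n^{1+\gamma}\bigr).
\end{equation}

\emph{The fibers have many targets.}
Let $U_y$ be the set of targets of the lines $L_i(P)$, for $P\in A_y$. By~(iii), these lines are distinct. So the queries $(P,i,v)$ with $P\in A_y$ correspond one-to-one to the vertices $v\in U_y$, and $\sum_y|U_y|=NM$. Also $|U_y|\le n/\lambda$. By Lemma~\ref{L-names} and \eqref{e-entropy},
\[
\eta:=\frac1{NM}\sum_y\sum_{v\in U_y}I(\id(v);Y_y)
\le O\Bigl(\frac{D^{1/s}n^{1+\gamma}}{NM}\Bigr)+\frac2\lambda .
\]
By \eqref{e-size} and \eqref{e-delta}, $\eta=o(1)$.

Now fix a query $(P,i,v)$, and let $y=\pi(P)$. The name $\id(v)$ is uniform. By the claim and \eqref{e-pinsker}, replacing it by an independent uniform name changes the probability of following $\Pi$ by at most $\sqrt{I(\id(v);Y_y)}$. Averaging over the $NM$ queries of color $i$ and using the concavity of the square root gives $|\rho(\Pi)-\rho_0(\Pi)|\le\sqrt\eta=o(1)$.
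\end{proof}

\subsection{Stretch analysis}
\begin{proof}[Proof of Theorem~\ref{T-tradeoff}]
The color of a random query is uniform. By Lemmas~\ref{L-confined} and~\ref{L-blind} and by \eqref{e-fake}, its route is $h$-short with probability at most
\[
\frac1c\sum_{\Pi\text{ confined}}\rho(\Pi)\le\frac1c\sum_\Pi\rho_0(\Pi)+o(1)\le\frac hc+o(1).
\]
This holds for every $\omega$. By Lemma~\ref{L-stretch} and the choice of $c$, for large $D$ some naming and some query have expected stretch at least $2h+1-\eps=4m-2s+3-\eps$. The distance of this query is at least $\lambda=n^{\Omega(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
Let $s=\lceil\sqrt{2k}\,\rceil$ and $m=k-\lfloor k/s\rfloor-1$. For $k\ge8$ we have $k-2\ge3\sqrt{k/2}$, so
\[
m\ge k-\sqrt{k/2}-1\ge\sqrt{2k}+1\ge s .
\]
Since $m<k(s-1)/s$, there is a $\gamma$ with $\frac1k<\gamma<\frac{s-1}{sm}$. For large $n$, the scheme stores at most $n^{1+\gamma}$ bits. Theorem~\ref{T-tradeoff} applies for every $\eps>0$, so the expected stretch is at least
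\begin{equation}\label{e-final}
4m-2s+3=4k-4\lfloor k/s\rfloor-2s-1 .
\end{equation}
Finally, $4k/s+2s=4\sqrt{2k}+2(s-\sqrt{2k})^2/s\le4\sqrt{2k}+1$.
\end{proof}

Corollary~\ref{C-sep} follows from Theorem~\ref{T-main} and Lemma~\ref{L-upper}.

The bound \eqref{e-final} holds for every $s$ with $2\le s\le k-\lfloor k/s\rfloor-1$. It exceeds $2k-1$ for every $k\ge7$, by taking $s=3$ for $k=8$ and $s=4$ otherwise. So the separation for expected stretch and average storage holds for every $k\ge7$.

\section{The exact stretch of dictionary schemes}\label{S-dict}
In this section, we prove Theorem~\ref{T-dict}, using the same graphs.

\begin{definition}\label{D-dict}
For every graph and every $\omega$, a \emph{dictionary scheme} assigns to every source $u$ and every name $\sigma$ a \emph{search walk} from $u$, which does not depend on the naming. Given the naming, it chooses for every vertex $v$ a set $W(v)\ni v$ of vertices that hold a \emph{record} of $v$. The route from $u$ to $v$ agrees with the search walk for $u$ and $\id(v)$ until it first meets $W(v)$, and is arbitrary afterwards. The number of records is $\sum_v|W(v)|$.
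\end{definition}

We charge nothing for the information needed to follow the search walks. Consider the scheme of~\cite[Theorem~5]{CKLR26}, with all ties in its preprocessing broken independently of the names. Its search walk visits a random sequence of pivots of $u$. The set $W(v)$ consists of the vertices that have $v$ in their bunch or in their cluster. So it is a dictionary scheme with $\Ot(n^{1+1/k})$ records.

\begin{proof}[Proof of Theorem~\ref{T-dict}]
We may assume $\gamma>0$. Let $m=k-1$, $s=2$, and $h=2m-1$. Choose $\delta>0$ with $(m+\delta)\gamma+2\delta<1$, let $c$ be large, and let $G$ be the graph of Section~\ref{S-graph}. Fix $\omega$, and choose the naming and the query $(P,i,v)$ at random. Suppose that the route is $h$-short. If it never meets $W(v)$, it agrees with the search walk throughout, and we include it in the first case below. Otherwise, let $x$ be its first vertex in $W(v)$.

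\emph{Case 1: the route enters the gadget of an $i$-line no later than it reaches $x$.}
Then $i$ is the color of one of the first $h$ lines in the trace of the search walk. This walk depends only on $P$ and $\id(v)$, and this pair is independent of $i$. So this case has probability at most $h/c$.

\emph{Case 2: the route reaches $x$ first.}
Let $X$ be the last gadget visited when the route reaches $x$, so $x$ is in the region of $X$. Let $C$ consist of the colors of the moves in the trace up to $X$, together with the color of $X$ if $X$ is a line. Then $i\notin C$.

We claim that $|C|\le m-1$. By Lemma~\ref{L-system}(A), the moves of the tour of the route have $w\le m-1$ colors. If $|C|\ge m$, then $w=m-1$, $X$ is a line, and neither its color nor $i$ is the color of a move. The tour then has at least $2w$ moves and two peeks, so its length is at least $2m>h$. This is a contradiction.

Let $\pi$ be the map of Lemma~\ref{L-system}(B) for $i$ and $C$. It is constant on $X$, and its value there is $\pi(P)$. Since $\pi$ is injective on the line of $v$, the triple $(v,X,C)$ determines $P$. The vertex $x$ is in at most two regions. So for every naming, each record $(v,x)$ accounts for at most $2^{c+1}$ queries in this case. By \eqref{e-size}, this case has probability $O(n^{1+\gamma}/(NM))=o(1)$.

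By Lemma~\ref{L-stretch}, the expected stretch is at least $(2h+1)(1-h/c)$. Since $c$ can be arbitrarily large, it is at least $2h+1=4k-5$.
\end{proof}

\section{Discussion}\label{S-Disc}
We determined the leading coefficient of the optimal expected stretch of name-independent routing with average storage. For general schemes, a gap of $O(\sqrt k)$ remains. By Theorem~\ref{T-dict}, a scheme with expected stretch below $4k-5$ would have to do more than search for a record, for example by decoding the answer from several tables.
\begin{problem}
Is $4k-5$ the optimal expected stretch of all name-independent schemes with $\Ot(n^{1/k})$ average storage?
\end{problem}

For deterministic routing and for worst-case storage, we raised the leading coefficient of the lower bound from $2$ to $4$, but we do not know that $4$ is tight. The schemes of~\cite{CKLR26} have coefficient $4/\ln2\approx5.77$ for deterministic routing with average storage. With worst-case storage in unweighted graphs, they have coefficient $8/\ln2\approx11.54$ for deterministic routing, and $8$ in expectation with an additive error of $O(k)$.
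\begin{problem}
Can deterministic name-independent routing achieve stretch $4k+o(k)$ with $\Ot(n^{1/k})$ average storage?
\end{problem}
\begin{problem}
Does $\Ot(n^{1/k})$ worst-case storage force a leading coefficient larger than $4$?
\end{problem}

\end{document}
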